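\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Cc}{\mathcal C}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1.}\ }

\title{Branching points in the two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we study the points at which the liquid, the solid and the mushy region of a weak solution of the two-phase Stefan problem meet, in any dimension. We prove an alternative. Either the material that has been both melted and frozen has positive upper density at the point, or the two free boundaries are Lipschitz graphs in a space-time neighborhood, and their spatial normals have modulus of continuity $1/|\log r|$. The second case holds for flat solutions and at every first contact between the phases. The modulus is optimal: at a typical regular point the mushy region ends in a cusp of width $\frac{2\pi}{1-|h|}\frac r{|\log r|}$, where $h$ is the mushy coefficient.
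\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper we describe how a melting front and a freezing front merge across a mushy region. In one dimension they meet at a single instant. In dimension $d\ge2$ they meet at different times in different places, and the three states coexist along a moving set of branching points. Paiano and Velichkov \cite[Appendix A]{PV26a} point out that the structure of the free boundaries in this situation is unknown, and suggest that they should be $C^1$ in space for flat smooth solutions. We prove $C^1$ regularity around the branching points of weak solutions, under a density condition that is implied by flatness. We also find the optimal modulus of continuity of the normals and the exact asymptotic width of the mushy region at its tip.

The introduction is organized as follows.
\begin{itemize}
\item Sections \ref{sub:notation} and \ref{sub:def} contain the notation and the definitions.
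\item In Section \ref{sub:main} we state the regularity results (Theorems \ref{t:main} and \ref{t:eps}).
\item In Section \ref{sub:cusp} we classify the regular branching points (Theorem \ref{t:cusp}).
\item Sections \ref{sub:about} and \ref{sub:plan} give the ideas of the proofs and the plan of the paper.
\end{itemize}

\subsection{Notation}\label{sub:notation}
Let $d\ge2$. We write $x=(x',x_d)$, $\nabla'=\nabla_{x'}$ and $v_d=\partial_{x_d}v$. Balls of $\R^d$ and $\R^{d-1}$ are denoted by $B_r$ and $B_r'$, and $P_r(x,t):=B_r(x)\times(t-r^2,t]$. Subscripts $\pm$ denote positive and negative parts, $v_\pm:=\max\{\pm v,0\}$. Superscripts $\pm$ label the liquid and the solid; in particular $\Omega^\pm:=\{\pm u>0\}$. To \emph{rescale} a solution means to replace $(u,\mu)$ by $(u,\mu)(rx,r^2t)$. Finally,
\[
\omega(r):=\frac1{1+|\log r|},\qquad 0<r\le1.
\]

\subsection{Enthalpy solutions and branching points - definitions}\label{sub:def}
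We use the notion of solution of \cite{PV26a}, with zero melting temperature and no source. Our results are local, so boundary conditions play no role.

\begin{definition}[Enthalpy solution]
Let $D\subset\R^d$ be open. A pair $(u,\mu)$ is an \emph{enthalpy solution} if $u\in H^1_{loc}(D\times[0,\infty))$, the map $t\mapsto\mu(\cdot,t)\in L^\infty(D)$ is weakly-$*$ continuous, $|\mu|\le1$, $\mu(\cdot,t)=\pm1$ a.e.\ in $\{\pm u(\cdot,t)>0\}$ for every $t$, and $\partial_t(u+\mu)=\Delta u$ in the sense of distributions.
\end{definition}

Throughout the paper we work in an open set $G\subset D$ which is initially mushy:
\begin{equation}\label{e:G}
u(\cdot,0)=0\ \text{ and }\ \mu(\cdot,0)=h\ \text{ in }G,\qquad h\text{ is Lipschitz},\qquad |h|\le1-\lambda_0<1 .
\end{equation}
Nothing is assumed outside $G$. A constant is \emph{universal} if it depends only on $d$ and $\lambda_0$. In $G$ we set
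\[
\lambda^\pm:=1\mp h,\qquad W^\pm(x,t):=\int_0^tu_\pm(x,s)\,ds,\qquad w:=W^+-W^-,\qquad W:=W^++W^-.
\]
The temperature $u$ is continuous (see Section \ref{s:prelim}). We denote by $\Mc$ the space-time interior of $\{W=0\}$. This is the part of the mushy region that no phase has reached yet. The \emph{reversal set}
\[
\Rc(t):=\{x\in G:\ W^+(x,t)>0\text{ and }W^-(x,t)>0\}
\]
consists of the points that have been both liquid and solid before time $t$.

\begin{definition}[Branching points]
A point $(x_0,t_0)\in G\times(0,\infty)$ is a \emph{branching point} if it belongs to $\overline{\Omega^+}\cap\overline{\Omega^-}\cap\overline\Mc$. It is \emph{regular} if $\Rc(t_0)$ has Lebesgue density zero at $x_0$.
\end{definition}

\subsection{Regularity of the free boundaries}\label{sub:main}

\begin{theorem}[Regularity at branching points]\label{t:main}
There is a universal $\eps_*>0$ with the following property. Let $(x_0,t_0)$ be a branching point of an enthalpy solution satisfying \eqref{e:G}, and suppose that
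\begin{equation}\label{e:density}
\limsup_{r\to0}\,r^{-d}\,|\Rc(t_0)\cap B_r(x_0)|<\eps_* .
\end{equation}
Then, after a rotation in space, the following hold in a neighborhood of $(x_0,t_0)$.
\begin{enumerate}
\item[(i)] \textbf{Graphs.} There are functions $f^-\le f^+$, Lipschitz in $(x',t)$, such that
\[
\Omega^+=\{x_d>f^+\},\qquad\Omega^-=\{x_d<f^-\},\qquad\Mc=\{f^-<x_d<f^+\}.
\]
\item[(ii)] \textbf{Continuity of the normals.} The functions $f^\pm(\cdot,t)$ are $C^1$, and
\[
|\nabla'f^\pm(x',t)-\nabla'f^\pm(y',t)|\le C\,\omega(|x'-y'|),
\]
with $C$ independent of $x',y',t$.
\item[(iii)] \textbf{The branching set.} There is a continuous function $T(x')$, the collision time, such that $f^+>f^-$ exactly when $t<T(x')$. The branching points are the points of the graphs with $t=T(x')$, and all of them are regular.
\item[(iv)] \textbf{The temperature.} $u$ is Lipschitz in $(x,t)$. Away from the branching points, $f^\pm$ are $C^1$ in $(x',t)$, $\nabla u_\pm$ are continuous up to the free boundaries, and the Stefan conditions hold pointwise.
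\end{enumerate}
\end{theorem}

It is enough to control $\Rc$ at one scale.

\begin{theorem}[$\eps$-regularity]\label{t:eps}
For every $K$ there is $\eps=\eps(d,\lambda_0,K)>0$ such that the following holds. Suppose that $B_r\subset G$, $\bar t>0$, and
\begin{equation}\label{e:eps}
|u|+r|\nabla h|\le\eps\ \text{ and }\ W\le Kr^2\ \text{ in }B_r\times[0,\bar t\,],\qquad|\Rc(\bar t\,)\cap B_r|\le\eps r^d .
\end{equation}
Then every branching point in $B_{r/2}\times(0,\bar t\,]$ is regular.
\end{theorem}

The last condition in \eqref{e:eps} holds when the solution is \emph{flat}, that is, when in $B_r$ the liquid has stayed in $\{x_d>-c\eps r\}$ and the solid in $\{x_d<c\eps r\}$, with $c=c(d)$. No lower bound on the temperature is required.

\begin{corollary}[First contact and stability]\label{c:first}
Let $x_0\in G$.
\begin{enumerate}
\item[(i)] Suppose that $(x_0,t_0)\in\overline{\Omega^+}\cap\overline{\Omega^-}$, and that $\overline{\Omega^+}\cap\overline{\Omega^-}$ does not meet $B_r(x_0)\times[0,t_0)$ for some $r>0$. Then $(x_0,t_0)$ is a regular branching point.
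\item[(ii)] Let $(x_0,t_0)$ be a regular branching point of $u$. Let $u_j\to u$ locally uniformly in $G\times[0,\infty)$ be solutions satisfying \eqref{e:G} with uniform constants. Then, for large $j$, all branching points of $u_j$ in a fixed neighborhood of $(x_0,t_0)$ are regular.
\end{enumerate}
\end{corollary}

\begin{remark}[On the density condition]
Some condition like \eqref{e:density} is needed. When a planar freezing front overtakes a thin liquid layer that separates it from the mushy region, the liquid disappears at a branching point where $\Rc$ has density $1/2$. We make no claim about the branching points at which \eqref{e:density} fails.
\end{remark}

\begin{remark}[On earlier work]
The regularity theory for the Stefan problem concerns either one-phase fronts \cite{Caf77,DFS21,FRS24} or a single interface between liquid and solid \cite{ACS96,ACS98}; see \cite{FGJ26,KW26} for recent work. In the presence of a mushy region, the known results include its monotonicity \cite{GZ91}, comparison principles \cite{KP11,PV26a} and the stability of the phases \cite{PV26b}. We are not aware of an earlier regularity result at branching points.

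Branching is better understood in other problems. The free boundaries are $C^{1,\alpha}$ in the two-phase Bernoulli problem \cite{DSV21}, $C^1$ in the two-phase membrane problem \cite{SUW07,SUW09}, and $C^{1,\log}$ in the triple membrane problem \cite{SY21}. In the two-phase membrane problem the phase is determined by the sign of the unknown. Here it is determined by the sign of $\partial_tw$. So the equation for $w$ depends on the whole history, and the liquid-solid interface is not a level set of $w$.
\end{remark}

\subsection{The shape of the mushy region}\label{sub:cusp}

\begin{theorem}[Logarithmic cusps]\label{t:cusp}
Let $(0,t_0)$ be a regular branching point. Choose coordinates with $\nabla'f^\pm(0,t_0)=0$, and let $h_0:=h(0)$. Exactly one of the following holds.
\begin{enumerate}
\item[(i)] \textbf{Tangential contact.} $|f^\pm(x',t_0)|\le C|x'|^{1+\alpha}$ for a universal $\alpha>0$, and the quotients $|u(\pm re_d,t_0)|/r$ have positive limits as $r\to0$.
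\item[(ii)] \textbf{Logarithmic cusp.} There are unit vectors $e_r\in\R^{d-1}$ such that, as $r\to0$ and uniformly for $|x'|\le r$,
\[
(f^+-f^-)(x',t_0)=\frac{2\pi}{1-|h_0|}\,\frac{(e_r\cdot x')_++o(r)}{|\log r|}.
\]
Moreover $|u(\pm re_d,t_0)|=r\,|\log r|^{-\frac{1\pm h_0}{1-|h_0|}+o(1)}$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Cusps are typical]\label{c:typical}
For almost every $t$, $\mathcal H^{d-2}$-almost every regular branching point at time $t$ is a logarithmic cusp. Every regular branching point near which $T$ is not constant is a limit of logarithmic cusps.
\end{corollary}

\begin{example}
Let $D=\R^d$ and let $h$ be constant. Take a growing radial ball of liquid and a growing radial ball of solid, placed so that they first touch at a time $t_0>0$. By the existence and uniqueness theorems of \cite{PV26a}, this solution continues after $t_0$. By Corollaries \ref{c:first} and \ref{c:typical}, logarithmic cusps accumulate at the contact point. Hence $\omega$ cannot be replaced by any $o(\omega)$ in Theorem \ref{t:main}. The slope of $u_\pm$ is nonzero at the contact point and zero at the cusps. So $\nabla u_\pm$ is not continuous up to the free boundary, and the solution is not classical in the sense of \cite[Appendix A]{PV26a}.
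\end{example}

\subsection{About the proof of the main theorem}\label{sub:about}
The proof has three parts.

We first show that $u$ is monotone in a wide cone of space-time directions. Outside $\Rc$, the function $w$ solves the two-phase membrane equation up to a small error. So the blow-up classification of Shahgholian, Uraltseva and Weiss gives flatness at one scale. The key fact is then that the time integral of the defect of monotonicity of $u$ is subharmonic. This is an integrated form of Kato's inequality (compare \cite{Car99}). We show that the defect vanishes to high order at the branching point, and then that it vanishes identically. The last step follows the idea of improving $\eps$-monotonicity scale by scale, as in \cite{ACS98}.

Next we study $w$ at a fixed time. The history enters only through the inequality $\pm w\lesssim|\nabla w|^2/(2\lambda^\pm)$ on the interface. It forces the opening $\theta$ of the mushy wedge to decrease by about $\theta^2$ from one scale to the next. A second order decrease of an angle is also the source of the logarithm in the work of Savin and Yu \cite{SY21}.

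Finally, where the fronts have merged, the interface solves the half-heat equation to leading order, provided time is measured by the heat flux. We use this in an absorption argument of the type of \cite{Sim97}.

\subsection{Plan of the paper}\label{sub:plan}
Section \ref{s:prelim} collects general facts on enthalpy solutions. In Section \ref{s:mono} we prove the monotonicity of the temperature. Section \ref{s:fixed} contains the analysis at a fixed time. In Section \ref{s:two} we treat the merged interface and prove Theorems \ref{t:main} and \ref{t:eps} and Corollary \ref{c:first}. In Section \ref{s:cusp} we prove Theorem \ref{t:cusp} and Corollary \ref{c:typical}.

\section{Preliminary results}\label{s:prelim}

\subsection{Basic properties}
We extend the solution by $(u,\mu)=(0,h)$ to $G\times(-\infty,0)$. Testing the equation with $\min\{u_\pm/s,1\}$ times a cutoff and letting $s\to0$ shows that $\nu^\pm:=(\Delta-\partial_t)u_\pm\ge0$. Hence $u$ is locally bounded. Besides standard linear theory, we use three known theorems.
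\begin{itemize}
\item[(F1)] Locally bounded enthalpy solutions have continuous temperature \cite{CE83}.
\item[(F2)] A nonnegative solution of $\Delta v=\lambda\ind_{\{v>0\}}$ in $\R^d$, with $\lambda>0$ constant and quadratic growth, is convex \cite{Caf98}.
\item[(F3)] Let $\Delta v=\lambda^+\ind_{\{v>0\}}-\lambda^-\ind_{\{v<0\}}$ near $0$, with constants $\lambda^\pm>0$. Suppose that $0\in\partial\{v>0\}\cap\partial\{v<0\}$ and $\nabla v(0)=0$. Then $v$ is $C^{1,1}$ near $0$, and every limit of $r^{-2}v(r\,\cdot)$ as $r\to0$ is a rotation of $\frac{\lambda^+}2(x_d)_+^2-\frac{\lambda^-}2(x_d)_-^2$ \cite{Ura01,SUW04}.
\end{itemize}
The equation gives
\begin{equation}\label{e:basic}
\partial_t\mu=\nu^+-\nu^-,\qquad\Delta w=u+\mu-h,\qquad\Delta W^\pm=u_\pm+\int_0^t\nu^\pm\ge0 .
\end{equation}
In particular $w$ is $C^1$ in $(x,t)$.

Let $|u|\le1$ in $P_\rho$, $|k|\le2$ and $v=(u-k)_\pm$. When the equation is tested with $v$, the latent heat contributes a term $\partial_tb$ with $0\le b\le2v$. So the usual energy inequality holds with $v^2+v$ in place of $v^2$ on the right-hand side. De Giorgi's iteration then gives
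\begin{equation}\label{e:DG}
\sup_{P_{\rho/2}}v\le C\Big(\frac1{|P_\rho|}\int_{P_\rho}v\Big)^{c},\qquad c=c(d)>0 .
\end{equation}

\begin{lemma}[Persistence and non-degeneracy]\label{l:nondeg}
Let $B=B_\rho(x)\Subset G$ and $s<t$. The following hold, as do the statements with the phases exchanged.
\begin{enumerate}
\item[(i)] If $u(\cdot,s)>0$ in $B$ and $u\ge0$ in $B\times[s,t]$, then $u>0$ in $B\times[s,t]$.
\item[(ii)] If $u(\cdot,s)\le0$ and $\mu(\cdot,s)\le1-\lambda_0$ in $B$, and $u(x,t)>0$, then $\sup_B\int_s^tu_+\ge\frac{\lambda_0}{2d}\rho^2$.
\item[(iii)] The sets $G\cap\partial\{W^\pm(\cdot,t)>0\}$ have measure zero, and at time $t$
\[
\Delta w=u+\lambda^+\ind_{\{w>0\}}-\lambda^-\ind_{\{w<0\}}\qquad\text{a.e.\ in }G\setminus\Rc(t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $\partial_t\mu\ge0$. So $\mu=1$ and $u$ is caloric, and the strong maximum principle applies.

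(ii) Let $Z=\int_s^tu_+$. If $Z(y)>0$, then $u(y,s')>0$ for some $s'\in(s,t)$. Near $y$ we have $\Delta Z\ge\int_s^{s'}\nu^+\ge\mu(s')-\mu(s)\ge\lambda_0$. Apply the maximum principle to $Z-\frac{\lambda_0}{2d}|\cdot-x|^2$ in $B\cap\{Z>0\}$.

(iii) Since $W^\pm(\cdot,t)$ is subharmonic, at a density point of its zero set we have $\sup_{B_{\rho/2}}W^\pm\le o(1)\sup_{B_\rho}W^\pm$. Thus $W^\pm$ vanishes there to infinite order, and by (ii) it vanishes in a neighborhood. So almost every point outside $\Rc(t)$ has a neighborhood which one of the phases has never entered. There the equation follows from (i) and \eqref{e:basic}.
\end{proof}

By continuity and Lemma \ref{l:nondeg}(ii), every branching point satisfies
\begin{equation}\label{e:branch}
u=w=|\nabla w|=0\ \text{ on }\{x_0\}\times[0,t_0],\qquad\sup_{B_\rho(x_0)}W^\pm(\cdot,t_0)\ge\tfrac{\lambda_0}{2d}\rho^2 .
\end{equation}

\subsection{The defect of monotonicity}
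For a space-time vector $\xi=(\xi',\xi_d,\xi_t)$ we set
\[
N_\xi(x,t):=\int_0^t\big(\partial_\xi u-|u|\big)_-(x,s)\,ds .
\]

\begin{lemma}\label{l:kato}
Suppose that $B_1\Subset G$ and $|(\xi',\xi_d)|\,|\nabla h|\le\lambda_0/8$ in $B_1$.
\begin{enumerate}
\item[(i)] $N_\xi(\cdot,t)$ is subharmonic in $B_1$ for every $t$.
\item[(ii)] If $\partial_\xi w-W\ge-c$ in $B_1\times[0,t_0]$, with $c>0$ small and universal, then $\partial_\xi w\ge W$ in $B_{1/2}\times[0,t_0]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $s>0$ let $g(y)=y+\frac s4(1-y^2)$, and set
\[
\tilde u=(e^{-s}u_+-e^su_-)(\cdot+s\xi),\quad\tilde\mu=g(\mu)(\cdot+s\xi),\quad v=u-\tilde u,\quad V=v+\mu-\tilde\mu .
\]
On $[-1,1]$ we have $e^{-s}\le g'\le e^s$. Mollifying the first identity of \eqref{e:basic} in space and using the chain rule, we get $\partial_tg(\mu)\ge e^{-s}\nu^+-e^s\nu^-$, in integrated form between any two times. Hence
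\begin{equation}\label{e:kato}
\Delta\int_a^bv\,dt\ge V(b)-V(a)\qquad\text{for all }a<b .
\end{equation}
Since $g(\pm1)=\pm1$, we have $\pm V\ge0$ where $\pm v>0$. The assumption on $\xi$ gives $V(\cdot,-1)\le-s\lambda_0/8$.

(i) For $\gamma>0$ let
\[
N^\gamma(x)=\max\sum_i\Big(\int_{a_i}^{b_i}v(x,\cdot)-\gamma(a_i+b_i+3)\Big),
\]
the maximum being over all finite, possibly empty, families $-1\le a_1\le b_1\le a_2\le\dots\le t$. Each interval costs at least $\gamma$, so the maximum is attained and $N^\gamma$ is continuous. Fix $x$ and a maximizer. No two of its times coincide, since otherwise we could delete or merge intervals. So each time can be decreased, unless it equals $-1$. This gives $v(x,b_i)\ge\gamma$, and either $v(x,a_i)\le-\gamma$ or $a_i=-1$. Thus $V(b_i)\ge0\ge V(a_i)$ near $x$. By \eqref{e:kato}, the sum with these fixed times is subharmonic near $x$, and it touches $N^\gamma$ from below at $x$. Hence $N^\gamma$ is subharmonic. Letting $\gamma\to0$, so is $\int_{-1}^tv_+$. Finally, $v/s\to|u|-\partial_\xi u$ in $L^2_{loc}$ as $s\to0$.

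(ii) Let $\Psi=\int_{-1}^tv$. Then $\Psi/s\to W-\partial_\xi w$ locally uniformly, so $\Psi\le2cs$ in $B_{3/4}\times[-1,t_0]$ for small $s$. Suppose that $\Psi(y,\cdot)$ is positive somewhere, with $y\in B_{1/2}$. For small $\gamma$ the function
\[
\Psi(x,t)-\gamma(t+1)-\tfrac{s\lambda_0}{32d}|x-y|^2
\]
has a positive maximum over $\overline{B_{1/4}(y)}\times[-1,t_0]$. If $c$ is small, it is attained at a point with $|x-y|<1/4$ and $t>-1$. There $v\ge\gamma$, so \eqref{e:kato} gives $\Delta\Psi(\cdot,t)\ge s\lambda_0/8$ near $x$. This contradicts maximality. Hence $\Psi\le0$ in $B_{1/2}$, and we let $s\to0$.
\end{proof}

\begin{lemma}[Decay of the defect]\label{l:porous}
In the setting of Lemma \ref{l:kato}, let $100\eta\le\sigma<R\le1$, and divide $[0,t]$ into $J$ intervals. Suppose that, for each interval $I$ and each $x\in B_{R-\sigma}$, there is a ball $B\subset B_{10\eta}(x)$ of radius $\eta/2$ with $\partial_\xi u\ge|u|$ a.e.\ in $B\times I$. Then
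\[
\int_{B_{R-\sigma}}N_\xi(\cdot,t)\le C(d)\,\frac{J\eta^2}{\sigma^2}\int_{B_R}N_\xi(\cdot,t).
\]
\end{lemma}

\begin{proof}
Let $I=[a,b]$, $Z=N_\xi(b)-N_\xi(a)\ge0$ and $\zeta=\Delta N_\xi(b)\ge0$. Then $\Delta Z\le\zeta$, and $Z=0$ in $B$. Adding to $Z$ the Green potential of $\zeta$ in $B_{20\eta}(x)$ gives a nonnegative superharmonic function. By the weak Harnack inequality, its average on $B_{10\eta}(x)$ is controlled by its average on $B$. Hence $\int_{B_{10\eta}(x)}Z\le C\eta^2\zeta(B_{20\eta}(x))$. By a covering argument,
\[
\int_{B_{R-\sigma}}Z\le C\eta^2\zeta(B_{R-\sigma/2})\le C\eta^2\sigma^{-2}\int_{B_R}N_\xi(\cdot,t).
\]
Sum over the intervals.
\end{proof}

\begin{lemma}[Almost one-dimensional functions]\label{l:1d}
Suppose that $|\Delta v|\le5$ and $|\nabla'v|\le\delta v_d$ in $B_{8\rho}(x)$, with $\delta\le1$, and that $v_d(x)\le\rho$. Then for $y\in B_{4\rho}(x)$
\[
|\nabla v(y)|\le C\rho,\qquad|v_d(y',y_d)-v_d(x',y_d)|\le C\delta^{1/3}\rho .
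\]
\end{lemma}

\begin{proof}
Let $\rho=1$. Write $v$ as a Newtonian potential, bounded in $C^{1,1/2}$, plus a harmonic function $H$. Harnack's inequality for $H_d+C\ge0$ bounds $v_d$, and hence $\nabla v$, in $B_7(x)$. So $\nabla v$ is bounded in $C^{1/2}(B_6(x))$. The function $v(y',\cdot)-v(x',\cdot)$ is $O(\delta)$ and bounded in $C^{1,1/2}$, so its derivative is $O(\delta^{1/3})$.
\end{proof}

\section{Monotonicity of the temperature}\label{s:mono}

We say that a solution is \emph{$\delta$-monotone up to time $t_1$} if the cylinder $\{|x'|<1/\delta,\ |x_d|<1/\delta\}$ is contained in $G$ and, a.e.\ in this cylinder for $t\le t_1$,
\begin{equation}\label{e:M}
|\nabla'u|\le\delta u_d,\qquad|\partial_tu|\le\delta u_d,\qquad|u|+|\nabla h|\le\delta .
\end{equation}

\begin{proposition}\label{p:mono}
For every $K$ and $\delta>0$ there is $\eps=\eps(d,\lambda_0,K,\delta)>0$ with the following property. Assume \eqref{e:eps}, and let $(x_0,t_0)\in B_{r/2}\times(0,\bar t\,]$ be a branching point. After moving $x_0$ to the origin, rotating and rescaling, the solution is $\delta$-monotone up to some time $t_1>t_0$.
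\end{proposition}

We first check that the density condition leads to \eqref{e:eps}. Projections on harmonic polynomials are used in a similar way in \cite{ASW10}.

\begin{lemma}\label{l:growth}
If \eqref{e:density} holds with $\eps_*$ small and universal, then $W(\cdot,t_0)\le Kr^2$ in $B_r(x_0)$ for all small $r$, with $K$ universal.
\end{lemma}

\begin{proof}
Let $x_0=0$ and $w_r=r^{-2}w(r\,\cdot,t_0)$. Let $\Pi_r$ be the projection of $w_r$, in $L^2(\partial B_1)$, on the homogeneous harmonic polynomials of degree two. Near $0$ we have $|\Delta w|\le3$, and $w=|\nabla w|=0$ at $0$. Expanding the Newtonian kernel to first order for $|y|<2r$ and to second order for $|y|>2r$, we get $|w_r-\Pi_r|\le C(d)$ in $B_1$ for small $r$. By Green's formula and Lemma \ref{l:nondeg}(iii),
\[
\frac r2\frac d{dr}\|\Pi_r\|^2=\int_{B_1}\Pi_r\Delta w_r\ge\frac{\lambda_0}2\int_{B_1}|w_r|-C\eps_*\sup_{B_1}|w_r|-C\ge c\|\Pi_r\|-C .
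\]
Hence $\limsup_{r\to0}\|\Pi_r\|\le C$. Since $W$ is subharmonic and equals $|w|$ outside $\Rc(t_0)$, we get $\sup_{B_{r/2}}W\le Cr^2+C\eps_*\sup_{B_r}W$ for small $r$. The claim follows by iteration.
\end{proof}

\subsection{Flatness at all scales}

\begin{lemma}\label{l:cone}
Let $\gamma>0$. If $\eps$ is small in the setting of Proposition \ref{p:mono}, then after a translation, a rotation and a rescaling we have $x_0=0$ and, in $B_1\times(-\infty,t_0]$, $|u|+|\nabla h|\le\gamma$ and
\begin{equation}\label{e:cone}
|\nabla'w|+|\partial_tw|\le\gamma w_d,\qquad\min\{W^+,W^-\}\le\gamma^2|x|^2,\qquad\pm u\ge0\ \text{ if }\pm x_d\ge\gamma|x| .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is small. It suffices to prove the claim along a subsequence of any sequence of solutions with $r=1$ and $\eps\to0$. We move the branching points to the origin and omit the index.

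\step{Step 1. Monotonicity of $w$}
Along a subsequence, $h$ tends to a constant and $w(\cdot,t_0)\to v$ in $C^1_{loc}(B_{1/2})$. By Lemma \ref{l:nondeg}(iii), $v$ solves the equation in (F3). The functions $W^\pm\ge w_\pm$ are subharmonic, bounded, and equal to $w_\pm$ outside $\Rc$. By the mean value inequality, $W^\pm(\cdot,t_0)\to v_\pm$ locally uniformly. By \eqref{e:branch}, (F3) applies to $v$. So, after rotating and rescaling by factors which tend to zero slowly, we may assume that
\[
W^\pm(\cdot,t_0)\to\tfrac12\lambda^\pm(x_d)_\pm^2\quad\text{locally uniformly in }\R^d,
\]
while the measure of $\Rc(t_0)$ still tends to zero locally.

Take any sequence of times $t\le t_0$, and let $v$ now be a limit of $w(\cdot,t)$. It solves the same equation, and $v_\pm=\lim W^\pm(\cdot,t)\le\frac12\lambda^\pm(x_d)_\pm^2$. So $v_\pm$ are as in (F2). Being convex and bounded on horizontal hyperplanes, they depend only on $x_d$. Thus $v_\pm=\frac12\lambda^\pm(\pm x_d-b^\pm)_+^2$ with $b^\pm\in[0,\infty]$, and $v_d\ge|v|$ in $B_1$. Since also $\partial_tw=u\to0$, we get $\partial_\xi w-W\ge-o(1)$ in $B_1\times[0,t_0]$, uniformly for bounded $\xi$ with $\xi_d=1$. Lemma \ref{l:kato}(ii) gives
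\[
|\nabla'w|+|\partial_tw|\le o(1)\,w_d\qquad\text{in }B_{1/2}\times[0,t_0].
\]

\step{Step 2. Confinement of the phases}
We show by induction that, for dyadic $\rho\le1/16$,
\begin{equation}\label{e:ind}
W^\mp(\cdot,t_0)\le\gamma^3\rho^2\qquad\text{in }B_\rho\cap\{\pm x_d\ge0\}.
\end{equation}
This holds for $\rho=1/16$. Assume it for some $\rho$. By \eqref{e:branch} and Lemma \ref{l:1d}, for all $t\le t_0$ we have $|\nabla w|\le C\rho$ in $B_\rho$, and $w_d=o(\rho)$ on $B_\rho\cap\{x_d=0\}$. In particular $W\le C\rho^2$ in $B_\rho$.

Let $y\in B_{3\rho/4}\cap\{x_d=0\}$ and $\zeta\rho\le z\le\rho/16$, where $\zeta\to0$ slowly. By the divergence theorem and $w_d\ge0$, the average of $\Delta w(\cdot,t)$ over $B_z'(y')\times(0,z)$ is at least $-o(1)$. Since $\Delta w\le-\lambda_0$ in the solid, $u_-$ vanishes on a fixed fraction of this cylinder at every time. The growth lemma for subcaloric functions, applied at all these scales, bounds $u_-(y,t)$ by $o(1)$ times the average of $u_-$ on $P_{\rho/4}(y,t)$. Integrating in $t$ gives $W^-(y,t_0)=o(\rho^2)$.

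By \eqref{e:ind} and Lemma \ref{l:nondeg}(ii), $W^-=0$ in $B_{7\rho/8}\cap\{x_d\ge C\gamma^{3/2}\rho\}$. The maximum principle in the slab $\{0<x_d<\gamma\rho\}$ now gives $W^-\le(o(1)+Ce^{-c/\gamma})\rho^2$ in $B_{\rho/2}\cap\{x_d\ge0\}$. The same argument applies to $W^+$, and the terms $o(1)$ do not depend on $\rho$. This proves \eqref{e:ind} for $\rho/2$. The last two conditions in \eqref{e:cone} follow from \eqref{e:ind} and Lemma \ref{l:nondeg}(ii), after one more rescaling.
\end{proof}

Assume from now on the conclusion of Lemma \ref{l:cone}. In $\{|x'|,|x_d|<1/2\}$ we have $\{\pm w>0\}=\{\pm(x_d-F^\pm)>0\}$, where $F^\pm$ take values in $[-\frac12,\frac12]$ and are $\gamma$-Lipschitz in $(x',t)$. By Lemma \ref{l:nondeg}(i), $\Omega^+$ coincides with $\{w>0\}$ in $\{x_d>\gamma|x|\}$. By Lemma \ref{l:nondeg}(ii) and \eqref{e:cone}, every liquid point $x$ is within distance $C\gamma|x|$ of $\{w>0\}$. Hence, for $t\le t_0$,
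\begin{equation}\label{e:F}
\{x_d>F^++C\gamma|x|\}\subset\Omega^+\subset\{x_d>F^+-C\gamma|x|\}.
\end{equation}
Moreover $F^+(0,t)$ is nonincreasing, and $F^+(0,t_0)=0$ by \eqref{e:branch}. These facts and the next lemma have symmetric versions for the solid.

\begin{lemma}\label{l:interior}
There is $q=q(d)$ such that the following holds. Given $\delta_1>0$, if $\gamma\le\gamma(d,\lambda_0,\delta_1)$, then there is $r_0>0$, depending on the solution, such that
\[
|\nabla'u|+\rho|\partial_tu|\le\delta_1u_d,\qquad\rho^q\le u\le2\rho\,u_d,\qquad\text{where }\rho:=x_d-F^+(x',t),
\]
at every $(x,t)\in\Omega^+$ with $t\le t_0$, $|x|\le r_0$ and $x_d\ge\sqrt\gamma\,|x|$.
\end{lemma}

\begin{proof}
Let $X_0=(x',F^+(x',t),t)$ and $\rho\le R\le1/4$. In $P_R(X_0)$, the boundary of $\Omega^+$ lies within $C\sqrt\gamma R$ of the horizontal hyperplane through $X_0$. Indeed, for $R\ge\sqrt\gamma|x|/4$ this follows from \eqref{e:F}, and for smaller $R$ the cylinder lies in the region where $\Omega^+=\{w>0\}$.

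Let $S(R)=\sup_{P_R(X_0)}u_+$. On the compact set $\{|y'|\le\frac14,\ F^++\frac1{10}\le y_d\le\frac14,\ s\le t_0\}$ the temperature has a positive minimum. A Harnack chain therefore gives $u(X_0+\frac R2e_d)\ge cR^{q-1}$, with $q=q(d)\ge2$ and $c$ independent of $(x,t)$. For small $r_0$ this proves $u\ge\rho^q$. It also shows that some scale $R\ge R_0$ is \emph{doubling}, meaning $S(R)\le2^qS(R/2)$, with $R_0>0$ independent of $(x,t)$.

Consider the caloric functions $0\le v\le1$ in $P_1\cap\{x_d>0\}$ which vanish on $\{x_d=0\}$ and have $\sup_{P_{1/2}}v\ge2^{-q}$. They form a compact family. By Hopf's lemma and boundary regularity there is $\kappa>0$ such that, at all scales below $\kappa$, each of them is as close as we wish, in relative terms, to a positive multiple of $x_d$. By compactness, if $\gamma$ is small and $R$ is doubling, the same holds for $u_+$ around $X_0$ at all scales in $[\kappa^2R,\kappa R]$. In particular these scales are doubling. If $r_0$ is small, we reach the scale $2\rho$ by iteration, and interior estimates conclude the proof.
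\end{proof}

\subsection{Proof of Proposition \ref{p:mono}}
We may assume that $\delta$ is small. We enlarge $q$ when needed, and choose dimensional exponents $q\ll L\ll M$. Then we take $\delta_1=10^{-5}\delta$, then $\gamma$ small, and finally a radius $r$, as small as needed in terms of the solution. Set
\[
\Cc:=\{\xi:\ \xi_d\ge\delta(|\xi'|+|\xi_t|/r)\},\qquad\Xi:=\Cc\cap\{\xi_d=1\},\qquad\mathcal D(R,t):=\sup_{\xi\in\Xi}\int_{B_R}N_\xi(\cdot,t).
\]
Let $\eta_0=r/1000$. At the points of Lemma \ref{l:interior} with $\rho\ge\eta_0/4$ we have
\begin{equation}\label{e:strict}
\partial_\xi u-|u|\ge|u|\ge\rho^q\qquad\text{for all }\xi\in\Xi .
\end{equation}

\step{Step 1. The defect is very small}
Let $\sqrt r\le R\le r_0$. By \eqref{e:strict}, at each time $t\le t_0$ the set $B_R\cap\{\partial_\xi u<|u|\}$ lies, up to a null set, within $\sqrt\gamma R$ of the three hyperplanes at heights $0$ and $F^\pm(0,t)$. Divide $[0,t_0]$ into $J\le C/\sqrt\gamma$ intervals on which the monotone functions $F^\pm(0,\cdot)$, truncated at $\pm2R$, vary by at most $\sqrt\gamma R$. Lemma \ref{l:porous} with $\eta=4\sqrt\gamma R$ gives
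\[
\mathcal D(R/2,t_0)\le C\sqrt\gamma\,\mathcal D(R,t_0).
\]
If $\gamma$ is small in terms of $M$, iteration yields $\mathcal D(r,t_0)\le\frac12r^{11M}$ for all small $r$. Hence $\mathcal D(r,t_1)\le r^{11M}$ for $t_1>t_0$ close to $t_0$. From now on all sets are intersected with $\{t\le t_1\}$.

\step{Step 2. The iteration}
Let $\eta_k=2^{-k}\eta_0$ and $R_0=r$. Let $R_{k+1}=R_k-20\eta_k$ if $\eta_k\ge r^{10}$, and $R_{k+1}=R_k-\eta_k^{1/4}$ otherwise. Then $R_k\ge r/2$. We claim that for every $k$:
\begin{itemize}
\item[$(A_k)$] $\mathcal D(R_k,t_1)\le\eta_k^M$;
\item[$(B_k)$] if $x\in B_{R_k}$ and $\pm u(x,t)>0$, then $\pm u\ge\eta_k^q$ and $\partial_\xi u-|u|\ge\eta_k^q$, for all $\xi\in\Xi$, in the box $B_{\eta_k/2}(x\pm\eta_ke_d)\times[t-r\eta_k,t+r\eta_k]$.
\end{itemize}
The claim implies $\mathcal D(r/2,t_1)=0$, and the proposition follows after rescaling by $\delta r/4$.

Step 1 gives $(A_0)$. For times up to $t_0$, $(B_0)$ follows from \eqref{e:F} and \eqref{e:strict}, with room to spare once $q$ is increased by one. It extends to $t_1$ close to $t_0$ by continuity, since by Lemma \ref{l:nondeg}(ii) the phases remain in $\{\pm x_d>-2\gamma r\}$ within $B_r$.

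Assume $(A_k)$ and $(B_k)$, and write $\eta=\eta_k$, $R=R_k$. If $\eta\ge r^{10}$, then $(A_{k+1})$ follows from Step 1. Otherwise divide $[0,t_1]$ into intervals $I$ of length at most $r\eta$. Either $u=0$ in $B_{\eta/2}(x)\times I$, or $(B_k)$ provides the ball required in Lemma \ref{l:porous}. So, with $C$ depending on $t_1$,
\[
\mathcal D(R_{k+1},t_1)\le C\eta^{1/2}r^{-1}\mathcal D(R,t_1)\le2^{-M}\eta^M ,
\]
which is $(A_{k+1})$. It remains to prove $(B_{k+1})$.

\step{Step 3. Approximate monotonicity}
Let $\ell=\eta^L$ and $U=e^{-x_d}u_+-e^{x_d}u_-$, so that $\partial_\xi U=e^{\mp x_d}(\partial_\xi u-|u|)$ in $\Omega^\pm$ for $\xi\in\Xi$. We claim that, for points $X,Y$ over $B_{R-\eta}$,
\begin{equation}\label{e:approx}
U(X)\le U(Y)+\ell\qquad\text{whenever }Y\in X+\ell e_d+\Cc .
\end{equation}
Let $Z$ be the midpoint of $X$ and $Y$, let $\rho=\ell/100$, and let $\bar U$ be the average of $U$ on $P_\rho(Z)$. Every vector from $P_\rho(X)$ to $P_\rho(Z)$, or from $P_\rho(Z)$ to $P_\rho(Y)$, lies in $\Cc$. Integrating along these vectors and using $(A_k)$, we get
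\[
\int_{P_\rho(X)}(U-\bar U)_++\int_{P_\rho(Y)}(U-\bar U)_-\le C\eta^M .
\]
In each of these cylinders, $U$ differs by at most $2\rho$ from a fixed increasing bi-Lipschitz function of $u$. So \eqref{e:DG} gives $U(X)\le\bar U+\ell/2$ and $U(Y)\ge\bar U-\ell/2$, if $M$ is large in terms of $L$.

\step{Step 4. Every liquid point lies below a liquid cone}
Call a point \emph{hot} if $U\ge2\ell$ and \emph{cold} if $U\le-2\ell$. By \eqref{e:approx}, $u>0$ in $X+\ell e_d+\Cc$ if $X$ is hot, and $u<0$ in $X-\ell e_d-\Cc$ if $X$ is cold. Let $\sigma=\eta^2$. For points over $B_{R-10\eta}$ we make two observations, which also have symmetric versions.

(a) \emph{If $u>0$ in $(Y+\Cc)\cap P_{5\eta}(Y)$, then $Y+\sigma e_d$ is hot.} Indeed, $(B_k)$ at $Y$ and a Harnack chain give $u(Y+\sigma e_d)\ge\eta^{2q}$.

(b) \emph{If $(y,s)$ is hot or cold and $t\ge s$, then $(y+2\sigma e_d,t)$ is hot or $(y-2\sigma e_d,t)$ is cold.} We may assume that $s$ is the last time up to $t$ at which $y$ is hot or cold; say it is hot. Then $U(y,\cdot)\ge-2\ell$ on $[s,t]$. By \eqref{e:approx}, the spatial cone with vertex $y+\ell e_d$ is liquid at time $s$, and $U\ge-3\ell$ in it during $[s,t]$. Since $\ell t_1\ll\sigma^2$, Lemma \ref{l:nondeg}(ii) and (i) show that the spatial cone with vertex $y+\sigma e_d$ stays liquid in $B_{6\eta}(y)$ during $[s,t]$. Before time $s$ we have the liquid space-time cone of $(y,s)$. So (a) applies at $Y=(y+\sigma e_d,t)$.

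Now let $x\in B_{R-20\eta}$ and $u(x,t)>0$. By Lemma \ref{l:nondeg}(ii), there is a hot point $(y,s)$ with $|y-x|\le\sigma$ and $s\le t$. By (a), $(x+5\sigma e_d,s)$ is hot. By (b), either $(x+7\sigma e_d,t)$ is hot or $(x+3\sigma e_d,t)$ is cold. The latter would give $u(x,t)<0$. Hence $u>0$ in $(x+8\sigma e_d,t)+\Cc$.

\step{Step 5. Proof of $(B_{k+1})$}
In this cone $u$ is caloric. Where the spatial distance from the boundary of the cone is at least $\eta/100$, the first and second derivatives of $U$ are bounded by $C\eta^{-4}$. There we use \eqref{e:approx} with $Y-X=\ell e_d+\sqrt\ell\,\xi$, and obtain $\partial_\xi u-u\ge-\ell^{1/3}$ if $L$ is large. We apply Harnack's inequality to the nonnegative caloric functions $u$ and $\partial_\xi u-u+\ell^{1/3}$. A point $(y,s)$ of the box in $(B_{k+1})$ is compared with $(x+\eta e_d,s-\eta^2)$, which lies in the box of $(B_k)$. We find that $u$ and $\partial_\xi u-u$ are at least $c(d)\eta^q-\ell^{1/3}\ge(\eta/2)^q$ at $(y,s)$, provided $2^{-q}\le c(d)/2$. The solid is treated in the same way. \qed

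\section{Monotone solutions at a fixed time}\label{s:fixed}

In Sections \ref{s:fixed} and \ref{s:two} the solution is $\delta$-monotone, and $o(1)$ denotes a quantity that tends to zero with $\delta$ and with the other small parameters of the statement. All estimates are used where $|x|$ and $w_d$ are bounded by a universal constant, and they are uniform there.

\subsection{The profile along vertical lines}
By \eqref{e:M}, $\Omega^\pm=\{\pm(x_d-f^\pm)>0\}$, where $f^-\le f^+$ take values in $[-1/\delta,1/\delta]$ and are $\delta$-Lipschitz in $x'$ and in $t$. By Lemma \ref{l:nondeg}(i), in the open set $\{f^+>f^-\}$ the function $f^+$ is nonincreasing in time and $f^-$ is nondecreasing. So a point between the graphs was between them at all earlier times. Thus $\Mc=\{f^-<x_d<f^+\}$, and
\[
\Delta w=u+\lambda^+\ind_{\Omega^+}-\lambda^-\ind_{\Omega^-}.
\]
We define three functions of $(x',t)$:
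\[
w_\Gamma:=w(x',f^\pm,t),\qquad m:=w_d(x',f^\pm,t)\ge0,\qquad\dd:=m+f^+-f^-.
\]
The choice of sign is irrelevant, because $w_\Gamma=m=0$ where $f^+>f^-$. The point $(x',f^\pm\pm\rho)$ is said to have \emph{depth} $\rho$. Note that $w_d$ is nondecreasing in time.

\begin{lemma}\label{l:vertical}
At a point of $\Omega^\pm$ of depth $\rho$,
\begin{gather}
\rho\,u_d=(1+o(1))|u|,\label{e:ud}\\
w_d=(1+o(1))(m+\lambda^\pm\rho),\qquad w=w_\Gamma\pm(1+o(1))\big(m\rho+\tfrac12\lambda^\pm\rho^2\big).\label{e:wd}
\end{gather}
Moreover, on each vertical line and for $s\le t$,
\begin{gather}
\pm w_\Gamma\le(1+o(1))\frac{m^2}{2\lambda^\pm},\label{e:memory}\\
\pm\big(f^\pm(t)-f^\pm(s)\big)\le Cm(t),\qquad m(s)\le2m(t).\label{e:disp}
\end{gather}
\end{lemma}

\begin{proof}
In each phase and at each time, $\Delta u=b\,u_d$ with $|b|\le\delta$. Rescale so that $\rho=1$, and normalize $|u|=1$ at the given point. Harnack's inequality and monotonicity give local bounds, and the Lipschitz boundary gives equicontinuity. As $\delta\to0$, every limit is harmonic in a half-space, vanishes on its boundary, and depends only on $x_d$. So it is linear, which proves \eqref{e:ud}.

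Let $v=w(\cdot,t)-w(\cdot,s)$ with $s<t$, and let $a<b$. Put $\varrho=b-a+\min\{v_d(x',a),v_d(x',b)\}$. We integrate $\Delta v$ over $B'_\varrho(x')\times(a,b)$, using Lemma \ref{l:1d} and the Lipschitz bound on $f^\pm$. This gives
\begin{equation}\label{e:1d}
v_d(x',b)-v_d(x',a)=\int_a^b\big(\mu(x',z,t)-\mu(x',z,s)\big)\,dz+o(\varrho).
\end{equation}
With $s=0$ we obtain \eqref{e:wd}. We also see that the depth of a point is at most $Cw_d$. Applying this and \eqref{e:wd} at time $s$ to the point $(x',f^\pm(t))$, where $w_d(s)\le m(t)$, gives \eqref{e:disp}.

Finally, by \eqref{e:ud} and \eqref{e:wd}, $\lambda^\pm u_\pm\le(1+o(1))\,w_du_d$ almost everywhere. Since $w_du_d=\partial_t(w_d^2/2)$, integration in time gives $\lambda^\pm W^\pm\le(1+o(1))w_d^2/2$. This implies \eqref{e:memory}.
\end{proof}

By \eqref{e:ud}, $|u|\le\delta\rho^{1/2}$ at depth $\rho\le1$. In the rest of this section $t$ is fixed and omitted. Given $x'$ and $r\le1$, let $\ell_p(y)=y_d-f^\pm(x')-p\cdot(y'-x')$, and let $Z_r$ be the cylinder $\{|y'-x'|\le r,\ |y_d-f^\pm(x')|\le r\}$. We set
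\[
E^\pm(r):=\min_p\sup_{y'\in B_r'(x')}\frac{|\ell_p(y',f^\pm(y'))|}r,\qquad
E_u^\pm(r):=\inf_{a>0,\,p}\ \sup_{\Omega^\pm\cap Z_r}\frac{|u/a-\ell_p|}r,
\]
and $a^\pm(r):=|u(x',f^\pm(x')\pm r)|/r$. We write $E=E^++E^-$, or $E(x',r,t)$ when the point matters. We have $E\le2\delta$ and, by \eqref{e:ud}, $E_u^\pm=o(1)$. Also,
\begin{equation}\label{e:a-osc}
|\log a^\pm(\rho)-\log a^\pm(r)|\le CE_u^\pm(r)\qquad\text{for }r/2\le\rho\le r .
\end{equation}

\begin{lemma}\label{l:Eu}
$E_u^\pm(r)\le C\sup_{r\le\rho\le1}(r/\rho)^{1/2}E^\pm(\rho)+o(1)\,r^{1/2}$.
\end{lemma}

\begin{proof}
Consider the liquid, drop the superscript, and scale $r$ to $1$. Since $E\le E_u$, for the slope $p$ which realizes $E$ there is $a$ such that $v=u/a-\ell_p$ satisfies $|v|\le CE_u$. Moreover $|v|\le E$ on the graph, and $|\Delta v|\le\delta r(1+|v_d|)$. A barrier gives $|v|\le CE$ in $Z_{3/4}\cap\Omega^+\cap\{\ell_p\le2E\}$. So in $Z_{1/2}\cap\{\ell_p>2E\}$, the function $v$ differs by at most $C(E+\delta r)$ from a harmonic function of size $CE_u$ which vanishes on $\{\ell_p=2E\}$. Expanding this function to first order, we get for small $\kappa$
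\[
E_u(\kappa r)\le C\kappa E_u(r)+C\kappa^{-1}\big(E(r)+\delta r\big).
\]
Fix $\kappa$ with $C\kappa\le\kappa^{3/4}$ and iterate.
\end{proof}

\subsection{Decay of the opening angle}
Fix $x'$, let $x_0=(x',f^+(x'))$, and freeze $\lambda^\pm$ at $x_0$. Let $A$ be a universal constant, to be chosen in Lemma \ref{l:improve}. An \emph{$\eps$-profile at scale $r$} is a pair of affine functions $\ell^\pm$, with $|\nabla\ell^\pm|=1$ and $\ell^\pm_d>0$, such that $\theta:=|\nabla\ell^+-\nabla\ell^-|\le\eps$ and
\begin{equation}\label{e:profile}
v^\pm:=w\mp\tfrac12\lambda^\pm(\ell^\pm)^2\quad\text{satisfies}\quad|v^\pm|\le A\eps^2r^2\ \text{ in }\Omega^\pm\cap B_r(x_0).
\end{equation}
We set $\sigma(y'):=(\ell^+-\ell^-)(y',f^+(x'))$. Roughly speaking, the fronts have merged where $\sigma>0$ and are apart where $\sigma<0$.

\begin{lemma}\label{l:structure}
Suppose that there is an $\eps$-profile at scale $r$, that $\dd(x')\le\eps r$, and that $\delta r^{1/2}\le\eps^3$. Then, as $\delta+\eps\to0$, we have $\nabla\ell^\pm=e_d+o(1)$ and, for $y'\in B'_{r/2}(x')$,
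\begin{equation}\label{e:structure}
\begin{gathered}
m=\pm\lambda^\pm\ell^\pm(y',f^\pm)+o(\eps r),\\
m=\tfrac12\lambda^+\lambda^-\sigma_++o(\eps r),\qquad f^+-f^-=\sigma_-+o(\eps r).
\end{gathered}
\end{equation}
At the points of $\Omega^\pm$ over $y'$ with depth $O(\eps r)$,
\begin{equation}\label{e:trace}
v^\pm=w_\Gamma\mp\frac{m^2}{2\lambda^\pm}+o(\eps^2r^2).
\end{equation}
\end{lemma}

\begin{proof}
Scale to $r=1$ and $x_0=0$, so that $|\Delta v^\pm|\le C\eps^3$. Where $f^+>f^-$ we have $w_\Gamma=0$. Where $f^+=f^-$, both inequalities in \eqref{e:profile} hold at the same point, and they approximate $w$ by terms of opposite signs. In both cases $\ell^\pm=O(\eps)$ on the graph of $f^\pm$. Hence $\nabla\ell^\pm=e_d+o(1)$.

At depth $N\eps$, interior estimates give $|\nabla v^\pm|\le C\eps/N+CN\eps^4$. Comparing with \eqref{e:wd}, and letting $N\to\infty$ slowly, we obtain the first identity in \eqref{e:structure}. Since $\lambda^++\lambda^-=2$, it follows that
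\[
\sigma=\frac{2m}{\lambda^+\lambda^-}-(1+o(1))(f^+-f^-)+o(\eps).
\]
This gives $\sigma(0)=O(\eps)$, and so $\sigma=O(\eps)$. The other two identities follow because $m\,(f^+-f^-)=0$. Inserting the first identity in the expansion of $w$ in \eqref{e:wd} gives \eqref{e:trace}.
\end{proof}

\begin{lemma}[Improvement of the profile]\label{l:improve}
There is a universal $A$ such that, for every small $\kappa$, there is $\eta>0$ with the following property. Suppose that $\delta,\eps\le\eta$, $\delta r^{1/2}\le\eps^3$, $\dd(x')\le\eta\eps r$, and that $\ell^\pm$ is an $\eps$-profile at scale $r$. Then there is a pair $\tilde\ell^\pm$ which satisfies \eqref{e:profile} with $(\eps/2,\kappa r)$ in place of $(\eps,r)$, and
\begin{equation}\label{e:angle}
|\nabla\tilde\ell^\pm-\nabla\ell^\pm|\le C\eps^2|\log\kappa|,\qquad\tilde\theta=\theta-\frac{\bar\lambda}{2\pi}\theta^2|\log\kappa|+O(\eps^2),
\end{equation}
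for some $\bar\lambda$ between $\lambda^+$ and $\lambda^-$. If $|w_\Gamma\mp m^2/(2\lambda^\pm)|\le\eta\eps^2r^2$ in $B'_{r/2}(x')$ for one choice of sign, we can take $\bar\lambda=\lambda^\pm$. If $E_u^\pm(r)\le C_1\eps$, and $\eta$ is small also in terms of $C_1$, then
\begin{equation}\label{e:slope}
\log\frac{a^\pm(\kappa r)}{a^\pm(r)}=-\frac{\lambda^\mp}{2\pi}\theta|\log\kappa|+O\big((1+C_1)\eps\big).
\end{equation}
The constants in \eqref{e:angle} and \eqref{e:slope} are universal; in particular they do not depend on $\kappa$.
\end{lemma}

\begin{proof}
Let $r=1$ and $x_0=0$. Here $o(1)$ refers to $\eta\to0$ with $\kappa$ fixed. By \eqref{e:structure}, $\sigma(y)=\theta\,e\cdot y+o(\eps)$ for a unit vector $e\in\R^{d-1}$.

\step{Step 1. The boundary values}
Let $V^\pm=\mp v^\pm/\eps^2$, so that $|V^\pm|\le A$ and $\Delta V^\pm=o(1)$. For a suitable $C$, the set $B_{1/2}\cap\{\pm\ell^\pm\ge C\eps\}$ lies in $\Omega^\pm$. In it we use orthonormal coordinates $(y,z)$ with $z=\pm\ell^\pm-C\eps$ and $y=x'+o(1)$. By \eqref{e:trace}, \eqref{e:memory} and \eqref{e:structure}, we have $V^\pm=\phi^\pm+o(1)$ on $\{z=0\}$, where
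\begin{equation}\label{e:phi}
\phi^\pm\ge0,\qquad\phi^++\phi^-=\frac{\lambda^+\lambda^-}4\,\frac{\theta^2}{\eps^2}\,(e\cdot y)_+^2 .
\end{equation}
In the layer between $\{z=0\}$ and the graph, $|V^\pm|\le|y|^2+o(1)$.

\step{Step 2. Expansion}
Up to $o(1)$, $V^\pm$ is the Poisson integral of $\phi^\pm\ind_{B'_{1/4}}$ plus a harmonic function of size $O(A)$ which vanishes on $B'_{1/4}\times\{0\}$. The Poisson kernel is $\frac2{d|B_1|}z(|y-\zeta|^2+z^2)^{-d/2}$. In $B_\kappa$, the part $|\zeta|\le2\kappa$ of the integral is $O(\kappa^2)$, because $\phi^\pm(\zeta)\le|\zeta|^2$. For $|\zeta|>2\kappa$ we expand the kernel to second order in $(y,z)$. This gives, in $\Omega^\pm\cap B_\kappa$,
\[
|V^\pm-z(b^\pm+q^\pm\cdot y)|\le C(d)\,\kappa^2(1+A\kappa)+o(1),
\]
where $b^\pm=O(A)$ and
\[
q^\pm=\frac2{|B_1|}\int_{2\kappa<|\zeta|<1/4}\phi^\pm(\zeta)\frac\zeta{|\zeta|^{d+2}}\,d\zeta+O(A).
\]
Take $A=16C(d)$ and $\kappa\le1/A$. Let $\tilde\ell^\pm$ be $\ell^\pm\mp\eps^2(b^\pm+q^\pm\cdot y)/\lambda^\pm$, divided by the length of its gradient, which is $1+o(\eps^2)$. Then \eqref{e:profile} holds with $(\eps/2,\kappa)$, and so does the first estimate in \eqref{e:angle}.

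\step{Step 3. The new angle}
We have
\[
\nabla\tilde\ell^+-\nabla\tilde\ell^-=\nabla\ell^+-\nabla\ell^--\eps^2\Big(\frac{q^+}{\lambda^+}+\frac{q^-}{\lambda^-}\Big)+o(\eps^2).
\]
By \eqref{e:phi}, $\phi^+/\lambda^++\phi^-/\lambda^-=\frac14\lambda(\zeta)\theta^2\eps^{-2}(e\cdot\zeta)_+^2$, with $\lambda(\zeta)$ between $\lambda^+$ and $\lambda^-$. Under the additional assumption on $w_\Gamma$ we can take $\phi^\pm=0$, and then $\lambda(\zeta)=\lambda^\pm$. Since $\int_{\mathbb S^{d-2}}(e\cdot\zeta)_+^3=|B_1|/\pi$, the second formula in \eqref{e:angle} follows.

\step{Step 4. The temperature}
If $E_u^+(1)\le C_1\eps$, there is $a>0$ such that $v=(\ell^+-u/a)/\eps$ is bounded by $C(1+C_1)$ in $\Omega^+\cap Z_1$. By \eqref{e:structure}, $v=\frac{\lambda^-\theta}{2\eps}(e\cdot y)_++o(1)$ on the graph over $B'_{1/2}$. So $v$ is $o(1)$-close to a bounded harmonic function in a half-ball with these boundary values. Since $\int_{\mathbb S^{d-2}}(e\cdot\zeta)_+=d|B_1|/(2\pi)$, the Poisson formula gives
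\[
\kappa^{-1}v(\kappa e_d)=\frac{\lambda^-\theta}{2\pi\eps}|\log\kappa|+O(1+C_1).
\]
This is \eqref{e:slope} for the liquid. The solid is symmetric.
\end{proof}

\begin{remark}\label{r:onephase}
Suppose that $m=0$ in $B'_r(x')$, that $\delta,\eps\le\eta$ and $\delta r^{1/2}\le\eps^3$, and that only the liquid half of \eqref{e:profile} is known. Then the liquid half of the two proofs applies with $\phi^+=0$, and no assumption on $\dd$ is needed. It gives $\tilde\ell^+$ and the first estimate in \eqref{e:angle}. The same holds for the solid, with center $(x',f^-(x'))$.
\end{remark}

\begin{proposition}\label{p:fixed}
Let $|x'|\le3$ and $|f^+(x')|\le1$. Suppose that $\delta$ and $\dd=\dd(x')$ are smaller than a universal constant. There are universal $C,K_0$ and $\alpha\in(0,1/4]$ such that the following hold for $r\le1$.
\begin{enumerate}
\item[(a)] There is $p$, independent of $r$, such that for $y'\in B_r'(x')$
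\[
|f^\pm(y')-f^+(x')-p\cdot(y'-x')|+m(y')\le C\big(r\omega(r)+\dd\big).
\]
\item[(b)] If $m(x')\ge K_0\,r\omega(r)$, then $m>0$ in $B'_r(x')$.
\item[(c)] If $m(x')=0$, then $f^\pm$ is differentiable at $x'$, with Taylor remainder at most $Cr\omega(r)$ in $B_r'(x')$. If also $\dd>0$, then $E(r)\le C(r/\dd)^\alpha$.
\item[(d)] $a^\pm(r)\le Ca^\pm(1)$ for $r\ge\dd^{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We fix $\kappa\le2^{-8}$ small, then $\eta$, and then $\eps_0\ll\eta$. If $\delta$ and $\dd$ are small, \eqref{e:wd} and $|\nabla'w|\le C\delta$ show that $\ell^\pm=x_d-f^+(x')$ is an $\eps_0$-profile at scale $1$. Let $r_k=\kappa^k$. As long as $\dd\le\eta\eps_kr_k$, Lemma \ref{l:improve} produces an $\eps_{k+1}$-profile at scale $r_{k+1}$, where
\begin{equation}\label{e:iteration}
\eps_{k+1}:=\max\{\theta_{k+1},\eps_k/2\}.
\end{equation}
The condition $\delta r_k^{1/2}\le\eps_k^3$ is preserved. If $\theta_k\ge\eps_k/2$, the logarithmic term in \eqref{e:angle} dominates. If $\theta_k<\eps_k/2$, then $\theta_{k+1}\le\frac34\eps_k$. In both cases $\eps_{k+1}\le\eps_k-\eps_k^2$. Hence
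\[
\eps_k\le C\omega(r_k),\qquad\sum_{j\ge k}\eps_j^2\le\eps_k .
\]
If $\dd=0$, the iteration never stops. Otherwise let $r_*,\eps_*$ correspond to the last $k$ with $\dd\le\eta\eps_kr_k$. Then $\frac12\eta\kappa\eps_*r_*\le\dd\le\eta\eps_*r_*$.

By \eqref{e:angle}, the gradients of $\ell^\pm$ change by at most $C\eps_k$ in total after step $k$. Together with \eqref{e:structure}, this proves (a).

Let $\dd>0$. If $\eps_0$ and $\delta$ are small in terms of $\eta\kappa$, then \eqref{e:structure} at scale $r_*$ shows that $m-(f^+-f^-)$ does not vanish in $B'_{cr_*}(x')$, with $c=c(\lambda_0,\eta,\kappa)$. Since $\dd\le Cr_*\omega(r_*)$, this proves (b). If $m(x')=0$, it shows that $m=0$ in $B'_{cr_*}(x')$. We then iterate Remark \ref{r:onephase}, starting at scale $cr_*$ with $\eps=\eps_*/c\le\eta$. For $r\le r_*$ the Taylor remainder is at most $C\eps_*(r/r_*)^\alpha r$, where $\kappa^\alpha=1/2$. With (a), this proves (c).

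By \eqref{e:structure}, $E(\rho)\le C\eps_k$ for $r_{k+1}\le2\rho\le r_k$, with $C$ independent of $\kappa$. Since $\eps_j\le2^{k-j}\eps_k$ for $j\le k$, Lemma \ref{l:Eu} gives $E_u^\pm(r_k)\le C_1\eps_k$, with $C_1$ independent of $\kappa$. So \eqref{e:slope} applies. If $\theta_k=\eps_k$, its right-hand side is negative, because $\kappa$ is small. By \eqref{e:angle}, once $\theta_k=\eps_k$ holds it holds at all later steps. Before that, $\eps_k=2^{-k}\eps_0$, which is summable. Thus $a^\pm(r)\le Ca^\pm(1)$ for $r\ge r_*$. Finally $r_*\le C\dd^{1/2}$, since $\eps_*\ge\eps_0r_*$. This and \eqref{e:a-osc} prove (d).
\end{proof}

\section{The merged interface and the proof of the main theorem}\label{s:two}

Proposition \ref{p:fixed} says nothing about the scales $r$ with $r\omega(r)\ll m$. There we use the evolution. We write $f=f^\pm$ where the two graphs agree.

\subsection{Linearization}
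Given $x'$, $r$ and $s_1<s_2$, we measure the elapsed time by
\[
\tau(s_1,s_2):=\frac1{2r}\int_{s_1}^{s_2}(a^++a^-)\,ds,\qquad a^\pm=a^\pm(x',r/2,s).
\]

\begin{lemma}\label{l:linear}
For every $\varkappa\in(0,1/20)$ the following holds if $\delta$ and $\eps\ge r^{1/2}$ are small. Suppose that $f^+=f^-$ in $B'_r(x')\times[s_1,s_2]$, that $\tau(s_1,s_2)\le1/10$, and that in this set
\begin{equation}\label{e:hyp}
E(y',\rho,s)\le\eps\max\{r/\rho,\ \rho/r\}^{1/2}\qquad\text{for all }\rho\le1 .
\end{equation}
Then the slopes which realize $E(x',r,s_1)$ and $E(x',r,s_2)$ differ by at most $C\eps$, and
\[
E(x',\varkappa r,s_2)\le C\varkappa\eps+C\varkappa^{-1}E(x',r,s_1).
\]
If $\tau(s_1,s_2)=1/10$, the last term can be omitted. The constant $C$ is universal.
\end{lemma}

\begin{proof}
Let $x'=0$, and divide lengths and temperatures by $r$. Let $\Lambda=(-\Delta')^{1/2}$, and let $\chi\in C_c^\infty(B_{3/4}')$ equal $1$ in $B'_{1/2}$. Let $l_s$ be the affine function that interpolates $f(\cdot,s)$ at $0$ and at the points $e_i/2$, and put $g=(f-l_s)/\eps$. Summing \eqref{e:hyp} over the dyadic scales below $r$ gives $\|g(\cdot,s)\|_{C^{1/2}(B_1')}\le C$.

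\step{Step 1. The heat fluxes}
Fix $s$, and write $u=a^\pm(x_d-l_s-\eps v^\pm)$ in $\Omega^\pm$. By Lemma \ref{l:Eu}, $|v^\pm|\le C$ in the unit cylinder. Moreover $v^\pm=g$ on the graph, and $|\Delta v^\pm|\le\delta(1+|v_d^\pm|)$. So $v^\pm$ are uniformly H\"older continuous up to the graph. By compactness, and after a vertical translation, each is $o(1)$-close to a bounded harmonic function in a half-cylinder with boundary values $g$. In $B'_{1/3}$, the outer normal derivative of such a function is $\Lambda(\chi g)+\Psi^\pm$, with $\|\Psi^\pm\|_{C^2}\le C$.

For a.e.\ $s$, the measures $\nu^\pm=\Delta u_\pm-\partial_tu_\pm$ are supported on the graph. We test them with $\phi\in C_c^\infty(B'_{1/3})$, multiplied by a cutoff in $x_d$ which equals $1$ near the graph. By \eqref{e:M}, the term $\partial_tu_\pm$ contributes $O(\delta ra^\pm)\sup|\phi|$. Moving the Laplacian to the test function, we obtain
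\[
\frac1{a^\pm}\int\phi\,d\nu^\pm=(1+|\nabla'l_s|^2)\int\phi\ \pm\ \eps\big\langle\Lambda(\chi g)+\Psi^\pm,\phi\big\rangle+o(\eps)\|\phi\|_{C^2}.
\]

\step{Step 2. The equation of the interface}
We use $\tau=\tau(s_1,s)$ as the time variable. The identity $\partial_t\mu=\nu^+-\nu^-$ becomes
\[
\partial_\tau f=c(\tau)-\eps\big(\Lambda(\chi g)+\Psi+\mathcal E\big)\qquad\text{in }B'_{1/3},
\]
where $\|\Psi\|_{C^2}\le C$ and $|\langle\mathcal E,\phi\rangle|\le o(1)\|\phi\|_{C^2}$. Let $H=(f-l_{s_1}-\int_0^\tau c)/\eps$. Its integrals against fixed test functions stay bounded, and $H-g$ is affine in space. So this affine function is bounded, which proves the claim about the slopes. It also shows that $H$ is bounded in $C^{1/2}$ in space, and that $\partial_\tau H+\Lambda(\chi H)=-\Psi-\mathcal E$ in $B'_{1/3}$, with a new $\Psi$ bounded in $C^2$.

\step{Step 3. Conclusion}
Let $\zeta\in C_c^\infty(B'_{1/3})$ equal $1$ in $B'_{1/4}$. Then $(\partial_\tau+\Lambda)(\zeta H)=F-\zeta\mathcal E$ in $\R^{d-1}$, where $F=[\Lambda,\zeta](\chi H)-\zeta\Psi$. The function $F$ is bounded because $H\in C^{1/2}$. It is bounded in $C^2(B'_{1/5})$ because there the kernel of the commutator vanishes near the diagonal.

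We apply Duhamel's formula for the Poisson semigroup $e^{-\tau\Lambda}$. The contribution of $F$ is bounded in $C^2(B'_{1/10})$. So is the contribution of the initial datum, if the final time is $1/10$. In general, the initial datum is $O(E(x',r,s_1)/\eps)$ in $L^\infty$. To remove the contribution of $\mathcal E$, we mollify at a scale which tends to zero slowly; this changes $H$ by $o(1)$. Taylor's formula in $B'_\varkappa$ concludes the proof.
\end{proof}

\begin{proposition}\label{p:C1}
Let the solution be $\delta$-monotone up to time $t_1$, with $\delta$ small and universal, and let $\dd(0,t_1)+|f^+(0,t_1)|\le\delta$. Then $f^\pm(\cdot,t_1)$ is differentiable at each $x'\in B_1'$, with Taylor remainder at most $Cr\omega(r)$ in $B_r'(x')$. If $\dd=\dd(x',t_1)>0$, then also $E(x',r,t_1)\le C(r/\dd)^\alpha$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:1d}, $\dd(\cdot,t_1)=o(1)$ in $B_3'$. Proposition \ref{p:fixed}(c) covers the points with $m=0$. Let $\mathcal S=\{(x',t):|x'|<2,\ t\le t_1,\ m>0\}$. By \eqref{e:disp}, Proposition \ref{p:fixed} applies at all points of $\mathcal S$.

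\step{Step 1. Choice of a time interval}
Let $(x',t)\in\mathcal S$ and $m(x',t)>K_0r\omega(r)$. Let $s_1$ be the largest time before $t$ at which
\[
\text{(I)}\ \ \tau(s_1,t)=1/10\qquad\text{or}\qquad\text{(II)}\ \ m(x',s_1)=K_0r\omega(r).
\]
By Proposition \ref{p:fixed}(b), $m>0$ in $B_r'(x')\times[s_1,t]$.

Let $x^\pm=(x',f(x',t)\pm r/2)$ and $\Delta^\pm(s)=w_d(x^\pm,t)-w_d(x^\pm,s)\ge0$. As long as $f(x',\cdot)$ stays within $r/4$ of $f(x',t)$ on $[s,t]$, \eqref{e:ud} and \eqref{e:1d} give
\[
\Delta^++\Delta^-=(2+o(1))\,r\,\tau(s,t),\qquad\Delta^+-\Delta^-=2\big(f(x',s)-f(x',t)\big)+o(r).
\]
By continuity the displacement never exceeds $r/5$, and these identities hold on all of $[s_1,t]$. By \eqref{e:wd} and Lemma \ref{l:1d}, it follows that
\begin{equation}\label{e:mcomp}
m(x',t)\le C\big(m(y',s)+r\big)\qquad\text{for }(y',s)\in B'_r(x')\times[s_1,t].
\end{equation}
On the other hand, \eqref{e:wd} and \eqref{e:disp} give $\Delta^\pm\le Cm(x',t)+o(r)$. Hence there is a universal $c_1\in(0,1)$ such that (II) must hold if $m(x',t)\le c_1r$.

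\step{Step 2. Decay of $E$}
For $\iota\in(0,1)$, $(x',t)\in\mathcal S$ and $\rho\le1$ set
\[
\Phi(x',\rho,t)=\omega(\rho)\min\Big\{1,\frac\rho{m(x',t)}\Big\}^{1/4}+\Big(\frac\rho{2-|x'|}\Big)^{1/2}+\Big(\frac\iota\rho\Big)^{1/2}.
\]
Since $E\le2\delta$ and $\Phi\ge c\,\iota^{1/4}$, the number $N=\sup E/\Phi$ is finite. We bound it independently of $\iota$. Assume $N\ge1$, and choose $(x',\rho,t)$ with $E\ge N\Phi/2$. Let $r=\rho/\varkappa$, with $\varkappa$ small and universal. Since $N\Phi\le4\delta$, we have $r\le(2-|x'|)/100$ if $\delta$ is small.

If $m(x',t)\le K_0r\omega(r)$, Proposition \ref{p:fixed}(a) gives $E\le C_\varkappa\omega(\rho)\le C_\varkappa\Phi$, so $N\le C_\varkappa$. Otherwise take $s_1$ as in Step 1. By \eqref{e:mcomp} and the definition of $N$, \eqref{e:hyp} holds with
\[
\eps=CN\Phi(x',r,t),\qquad r^{1/2}\le\eps\le C\varkappa^{-1/2}N\Phi(x',\rho,t)\le C\varkappa^{-1/2}\delta .
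\]
In case (II), Proposition \ref{p:fixed}(a) gives $E(x',r,s_1)\le C\omega(r)$, and \eqref{e:mcomp} gives $m(x',t)\le Cr$. So $E(x',r,s_1)\le C_\varkappa\Phi(x',\rho,t)$. In both cases, Lemma \ref{l:linear} yields
\[
\tfrac12N\le C\varkappa^{1/2}N+C_\varkappa .
\]
We fix $\varkappa$ with $C\varkappa^{1/2}\le1/4$ and let $\iota\to0$. For $(x',t)\in\mathcal S$ with $|x'|\le3/2$ we obtain
\begin{equation}\label{e:decay}
E(x',\rho,t)\le C\omega(\rho)\min\{1,\rho/m(x',t)\}^{1/4}.
\end{equation}

\step{Step 3. The slopes}
Fix $x'\in B'_1$ with $m:=m(x',t_1)>0$, and let $p(r,s)$ be a slope which realizes $E^+(x',r,s)$. Let $s_0$ be the first time at which $f^+=f^-$ at $x'$. Then $\dd(x',s_0)=0$. Let $p_0$ be the slope given by Proposition \ref{p:fixed}(a) at time $s_0$. By \eqref{e:disp} and Proposition \ref{p:fixed}(a), for $s\ge s_0$ and $y'\in B_r'(x')$,
\[
|f^\pm(y',s)-f(x',s_0)-p_0\cdot(y'-x')|\le C\big(r\omega(r)+m(x',s)\big).
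\]
Thus $|p(r,s)-p_0|\le C\omega(r)$ whenever $m(x',s)\le K_0r\omega(r)$.

We claim that $|p(r,t_1)-p_0|\le C\omega(r)$ for all $r\ge m/c_1$. We may assume that $r$ is small and $m>K_0r\omega(r)$. Then case (II) of Step 1 holds, so the bound is true at time $s_1$. By \eqref{e:decay}, Lemma \ref{l:linear} applies with $\eps=C\omega(r)$, and it transfers the bound to time $t_1$.

For $r\le m/c_1$, the bounds \eqref{e:decay} are summable over the dyadic scales below $r$, with sum at most $C\omega(r)$. So $p(r,t_1)$ converges as $r\to0$, and it is within $C\omega(r)$ of its limit for every $r\le1$. Together with \eqref{e:decay}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:eps}}
By Lemma \ref{l:growth} and \eqref{e:branch}, condition \eqref{e:density} implies \eqref{e:eps} in small balls around $x_0$, with $\bar t=t_0$. So, in the setting of either theorem, Proposition \ref{p:mono} applies. We may assume that $x_0=0$ and that the solution is $\delta$-monotone beyond $t_0$. We prove (i)--(iv); Theorem \ref{t:eps} is then contained in (iii).

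\step{Step 1. Proof of (i) and (ii)}
Claim (i) was shown at the beginning of Section \ref{s:fixed}. Since $f^\pm(0,t_0)=\dd(0,t_0)=0$, Proposition \ref{p:C1} applies at all times near $t_0$. A uniform Taylor remainder $Cr\omega(r)$ at every point gives (ii).

\step{Step 2. Proof of (iv)}
By Lemma \ref{l:Eu} and Proposition \ref{p:C1},
\begin{equation}\label{e:Eu-final}
E_u^\pm(r)\le C\min\{\omega(r),(r/\dd)^\alpha\}.
\end{equation}
The sum of these bounds over dyadic $r\le\dd^{1/2}$ is bounded independently of $\dd$. By \eqref{e:a-osc} and Proposition \ref{p:fixed}(d), $a^\pm$ is bounded at all scales. By \eqref{e:ud} and \eqref{e:M}, $u$ is Lipschitz.

Where $\dd>0$, the graphs are locally uniformly $C^{1,\alpha}$ in space, and $\Delta u$ is bounded in each phase. So $\nabla u_\pm$ is H\"older continuous in space up to the graphs. By interpolation, $\nabla u_\pm$ and $\nabla'f^\pm$ are continuous in time as well. The identity $\partial_t\mu=\nu^+-\nu^-$ now expresses $\partial_tf^\pm$ as a continuous function, through the Stefan conditions. Step 3 shows that $\dd>0$ away from the branching points.

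\step{Step 3. Proof of (iii)}
By \eqref{e:a-osc} and \eqref{e:Eu-final}, for every $\beta>0$ we have $u_d\ge c_\beta\rho^\beta$ at depth $\rho$, near $(0,t_0)$. Let $s<t$ and $\rho>\dd(x',s)+\dd(x',t)$. By \eqref{e:disp}, during $[s,t]$ the fronts over $x'$ stay in an interval of length $C\rho$. At the point at distance $\rho$ above this interval, $c_\beta\rho^\beta(t-s)\le w_d(\cdot,t)\le C\rho$. Hence
\begin{equation}\label{e:time}
t-s\le C_\beta\big(\dd(x',s)+\dd(x',t)\big)^{1-\beta}.
\end{equation}
So for each $x'$ the continuous function $m-(f^+-f^-)$ vanishes at most once. Since $m(s)\le2m(t)$ and the gap never reopens, it is negative before its zero and positive after it. This applies at $x'=0$, with zero $t_0$. Therefore for $x'$ near $0$ there is exactly one zero $T(x')$, and $T$ is continuous.

The points of the graphs with $t=T(x')$ lie in $\overline\Mc$, so they are branching points. Conversely, $\dd=0$ at a branching point by \eqref{e:branch}. By \eqref{e:disp},
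\begin{equation}\label{e:R}
\Rc(t)\subset\{|x_d-f^+(x',t)|\le Cm(x',t)\}.
\end{equation}
By Proposition \ref{p:fixed}(a), this set has density zero at every point with $\dd=0$. \qed

\begin{proof}[Proof of Corollary \ref{c:first}]
(i) By Lemma \ref{l:nondeg}(i), a point of $B_r(x_0)$ that enters a phase stays in it until time $t_0$. So $\Rc(t_0)\cap B_r(x_0)=\emptyset$. By Lemma \ref{l:nondeg}(ii), every small ball around $x_0$ meets both phases at times $t<t_0$ close to $t_0$. The closures of the phases are disjoint at these times, so the ball also contains a point of $\Mc$.

(ii) By \eqref{e:R} and Lemma \ref{l:growth}, $u$ satisfies \eqref{e:eps} with strict inequalities, in a small ball around $x_0$ and for some $\bar t>t_0$. By Lemma \ref{l:nondeg}(ii), the reversal sets of $u_j$ lie in arbitrarily small neighborhoods of $\overline{\{W^+(\cdot,\bar t)>0\}}\cap\overline{\{W^-(\cdot,\bar t)>0\}}$. By Lemma \ref{l:nondeg}(iii), this set differs from $\Rc(\bar t)$ by a null set. So Theorem \ref{t:eps} applies to $u_j$.
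\end{proof}

\section{Asymptotics at regular branching points}\label{s:cusp}

\begin{proof}[Proof of Theorem \ref{t:cusp}]
Since the density of $\Rc(t_0)$ is zero, Proposition \ref{p:mono} applies with every $\delta>0$. The direction of monotonicity is within $O(\delta)$ of the normal, so we may take it to be $e_d$. Consequently the terms $o(1)$ of Section \ref{s:fixed} tend to zero with the scale. In this proof constants may depend on the solution.

\step{Step 1. The alternative}
Since $\dd(0,t_0)=0$, the iteration \eqref{e:iteration} never stops. If $\eps_k=2^{-k}\eps_0$ for all $k$, then \eqref{e:structure} and \eqref{e:angle} give
\begin{equation}\label{e:tangential}
|f^\pm(x',t_0)|+\dd(x',t_0)\le C|x'|^{1+\alpha}.
\end{equation}
By Lemma \ref{l:Eu} and \eqref{e:a-osc}, $a^\pm(r)$ has a positive limit. This is case (i).

Otherwise $\eps_k=\theta_k$ for all large $k$, and \eqref{e:angle} shows that $\theta_k$ is comparable to $1/k$. Let $\Theta(r)=r^{-1}\sup_{B_r'}(f^+-f^-)$. By \eqref{e:structure}, for $r_{k+1}\le2r\le r_k$,
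\begin{equation}\label{e:Theta}
\Theta(r)=(1+o(1))\theta_k,\qquad f^+-f^-=\Theta(r)\big((e_r\cdot x')_++o(r)\big)\ \text{ in }B_r',
\end{equation}
for some unit vector $e_r$. So $\Theta$ is comparable to $\omega$, which excludes (i).

\step{Step 2. Asymptotic laws}
We can restart the iteration from a small scale with any smaller $\kappa$. We still have $\eps_k=\theta_k$ and \eqref{e:Theta}. By \eqref{e:Eu-final}, $E_u^\pm(r_k)\le C_1\theta_k$ with $C_1$ independent of $\kappa$. From \eqref{e:angle},
\begin{equation}\label{e:ode}
\frac1{\theta_{k+1}}-\frac1{\theta_k}=\frac{\bar\lambda_k}{2\pi}|\log\kappa|+O(1).
\end{equation}
Summing \eqref{e:slope} over $k$ and then letting $\kappa\to0$, we also get
\begin{equation}\label{e:a}
\log a^\pm(r)=-\Big(\frac{\lambda^\mp}{2\pi}+o(1)\Big)\int_r^1\Theta(\rho)\frac{d\rho}\rho .
\end{equation}
We show in Step 3 that one can take $\bar\lambda_k=\min\{\lambda^+,\lambda^-\}=1-|h_0|$ for large $k$. Summing \eqref{e:ode} and letting $\kappa\to0$ then gives $\Theta(r)|\log r|\to2\pi/(1-|h_0|)$. With \eqref{e:Theta} and \eqref{e:a}, this proves (ii).

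\step{Step 3. The value of $\bar\lambda_k$}
There is nothing to prove if $h_0=0$. By symmetry, assume $\lambda^+<\lambda^-$. The integral in \eqref{e:a} diverges, so $a^+(r)/a^-(r)\to0$. By Lemma \ref{l:improve}, it suffices to show that
\begin{equation}\label{e:goal}
w_\Gamma-\frac{m^2}{2\lambda^+}=o\big(r^2\omega(r)^2\big)\qquad\text{at }(y',t_0),\text{ uniformly for }|y'|\le r .
\end{equation}
Let $m=m(y',t_0)\le Cr\omega(r)$. By \eqref{e:memory} we may assume $m\ge r^2$. By \eqref{e:time}, the interval $I=[T(y'),t_0]$ has length at most $Cr^{3/4}$. By \eqref{e:disp}, there are points $y^\pm$ over $y'$ which lie in $\Omega^\pm$, at depth comparable to $m$, throughout $I$.

The sum of $\omega$ over the dyadic scales between $r^2$ and $r^{1/2}$ is bounded. So by \eqref{e:ud}, \eqref{e:a-osc} and \eqref{e:Eu-final}, $u_d(y^\pm,s)$ is comparable to $a^\pm(y',r^{1/2},s)$ for $s\in I$. By \eqref{e:M}, the latter is comparable to $a^\pm(0,r^{1/2},t_0)$, because $|y'|+|s-t_0|\ll r^{1/2}$. Therefore
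\[
\int_Iu_d(y^+,s)\,ds=o(1)\int_Iu_d(y^-,s)\,ds\le o(1)\,w_d(y^-,t_0)=o(m),
\]
and $\int_Iu(y^+,s)\,ds=o(m^2)$. So the quantity $\frac12w_d^2-\lambda^+w$ at $y^+$ changes by $o(m^2)$ during $I$. By \eqref{e:wd}, it equals $o(m^2)$ at time $T(y')$, and $\frac12m^2-\lambda^+w_\Gamma+o(m^2)$ at time $t_0$. This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:typical}]
The regular branching points are covered by countably many neighborhoods as in Theorem \ref{t:main}, so we work in one of them. At a tangential contact, \eqref{e:tangential} and \eqref{e:time} with small $\beta$ show that $T$ is differentiable with zero gradient. If a neighborhood contains no cusp, $T$ is therefore locally constant there. This proves the second claim.

Let $S$ be the set where $T$ is differentiable with zero gradient. For every $\eps>0$, $S$ is a countable disjoint union of Borel sets on which $T$ is $\eps$-Lipschitz. Eilenberg's inequality \cite[2.10.25]{Fed69}, applied to each of them, gives
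\[
\int^*\mathcal H^{d-2}\big(S\cap\{T=t\}\big)\,dt\le C\eps\,|S| .
\]
Letting $\eps\to0$ proves the first claim.
\end{proof}

\begin{thebibliography}{SUW09}

\bibitem[ACS96]{ACS96} I. Athanasopoulos, L. Caffarelli and S. Salsa, \emph{Regularity of the free boundary in parabolic phase-transition problems}, Acta Math. \textbf{176} (1996), 245--282.

\bibitem[ACS98]{ACS98} I. Athanasopoulos, L. Caffarelli and S. Salsa, \emph{Phase transition problems of parabolic type: flat free boundaries are smooth}, Comm. Pure Appl. Math. \textbf{51} (1998), 77--112.

\bibitem[ASW10]{ASW10} J. Andersson, H. Shahgholian and G. S. Weiss, \emph{Uniform regularity close to cross singularities in an unstable free boundary problem}, Comm. Math. Phys. \textbf{296} (2010), 251--270.

\bibitem[Caf77]{Caf77} L. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. \textbf{139} (1977), 155--184.

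\bibitem[Caf98]{Caf98} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. \textbf{4} (1998), 383--402.

\bibitem[Car99]{Car99} J. Carrillo, \emph{Entropy solutions for nonlinear degenerate problems}, Arch. Ration. Mech. Anal. \textbf{147} (1999), 269--361.

\bibitem[CE83]{CE83} L. Caffarelli and L. C. Evans, \emph{Continuity of the temperature in the two-phase Stefan problem}, Arch. Ration. Mech. Anal. \textbf{81} (1983), 199--220.

\bibitem[DFS21]{DFS21} D. De Silva, N. Forcillo and O. Savin, \emph{Perturbative estimates for the one-phase Stefan problem}, Calc. Var. Partial Differential Equations \textbf{60} (2021); arXiv:2007.08611.

\bibitem[DSV21]{DSV21} G. De Philippis, L. Spolaor and B. Velichkov, \emph{Regularity of the free boundary for the two-phase Bernoulli problem}, Invent. Math. \textbf{225} (2021), 347--394.

\bibitem[Fed69]{Fed69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

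\bibitem[FGJ26]{FGJ26} F. Ferrari, D. Giovagnoli and D. Jesus, \emph{A transmission problem arising from the two-phase Stefan problem}, arXiv:2608.24734.

\bibitem[FRS24]{FRS24} A. Figalli, X. Ros-Oton and J. Serra, \emph{The singular set in the Stefan problem}, J. Amer. Math. Soc. \textbf{37} (2024), 305--389.

\bibitem[GZ91]{GZ91} I. G. G\"otz and B. B. Zaltzman, \emph{Nonincrease of mushy region in a nonhomogeneous Stefan problem}, Quart. Appl. Math. \textbf{49} (1991), 741--746.

\bibitem[KP11]{KP11} I. C. Kim and N. Po\v z\'ar, \emph{Viscosity solutions for the two-phase Stefan problem}, Comm. Partial Differential Equations \textbf{36} (2011), 42--66.

\bibitem[KW26]{KW26} D. Kriventsov and G. S. Weiss, \emph{A complete classification of singularities for radial solutions of the Stefan problem}, arXiv:2610.05434.

\bibitem[PV26a]{PV26a} F. Paiano and B. Velichkov, \emph{An elliptic regularization approach to the Stefan problem}, arXiv:2606.00885.

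\bibitem[PV26b]{PV26b} F. Paiano and B. Velichkov, \emph{Energy dissipation and free boundary stability of the Stefan problem}, arXiv:2610.06267.

\bibitem[Sim97]{Sim97} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997), 391--407.

\bibitem[SUW04]{SUW04} H. Shahgholian, N. Uraltseva and G. S. Weiss, \emph{Global solutions of an obstacle-problem-like equation with two phases}, Monatsh. Math. \textbf{142} (2004), 27--34.

\bibitem[SUW07]{SUW07} H. Shahgholian, N. Uraltseva and G. S. Weiss, \emph{The two-phase membrane problem---regularity of the free boundaries in higher dimensions}, Int. Math. Res. Not. (2007), rnm026.

\bibitem[SUW09]{SUW09} H. Shahgholian, N. Uraltseva and G. S. Weiss, \emph{A parabolic two-phase obstacle-like equation}, Adv. Math. \textbf{221} (2009), 861--881.

\bibitem[SY21]{SY21} O. Savin and H. Yu, \emph{Free boundary regularity in the triple membrane problem}, Ars Inven. Anal. (2021), Paper No. 3.

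\bibitem[Ura01]{Ura01} N. Uraltseva, \emph{Two-phase obstacle problem}, J. Math. Sci. \textbf{106} (2001), 3073--3077.

\end{thebibliography}
\end{document}
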